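\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,enumitem,geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\skp}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Optimal regularity of planar $p$-harmonic maps]{Optimal regularity of planar $p$-harmonic maps\\ and new examples in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{p-Laplace system, p-harmonic maps, optimal regularity, monotonicity formula}
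\subjclass[2020]{35J92, 35B65, 35J47}

\begin{abstract}
We determine the optimal regularity of $p$-harmonic maps from a planar domain to $\R^N$ for all $1<p<\infty$ and $N\geq2$. The gradient is of class $C^{\alpha}$ with $\alpha=6/(p+\sqrt{p^2+12p-12})$, endpoint included. This matches the planar example of Balci, Behn, Diening and Storn, and it proves the conjecture of Balci, Diening and Weimar in the plane. The planar exponent does not persist in all dimensions: for large $p$ and large $n$ we construct $p$-harmonic maps on $\R^n$ that are less regular.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper we ask how irregular a vectorial $p$-harmonic function can be. We answer this question completely in the plane, and we construct examples in high dimensions that fall below the planar threshold.

Let $1<p<\infty$. A map $u$ from an open subset of $\R^n$ to $\R^N$ is $p$-harmonic if it belongs to $W^{1,p}_{\mathrm{loc}}$ and is a weak solution of
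\begin{equation}\label{eq:plap}
\diver(|\nabla u|^{p-2}\nabla u)=0,
\end{equation}
where $|\nabla u|$ is the Frobenius norm. Its gradient is H\"older continuous \cite{Uhl77,Tol83,AF89}. For $s>0$ we write $C^s$ for $C^{j,s-j}$, where $j$ is the integer with $j<s\leq j+1$; only $C^1$ keeps its usual meaning in qualitative statements. Let $\alpha(n,N,p)$ be the supremum of all $s$ such that $\nabla u\in C^s_{\mathrm{loc}}$ for every $p$-harmonic map in these dimensions.

In the scalar planar case and for $p\ne2$, Iwaniec and Manfredi \cite{IM89} (see also \cite{Aro88}) showed
\[
\alpha(2,1,p)=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}.
\]
The scalar theory has recently moved forward. Uniform planar estimates of higher order are proved in \cite{MSTU26}. Following \cite{LL26}, Oh \cite{Oh26} showed $\alpha(n,1,p)=\alpha(2,1,p)$ for $p>2$ close to $2$. Large $p$ is studied in \cite{MWZ26}, and new homogeneous solutions are constructed in \cite{KS26}. For $N\geq 2$ and $p\neq2$, to our knowledge, no value of $\alpha(n,N,p)$ with $n\geq2$ was known.

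Upper bounds for $N\geq2$ are due to Balci, Behn, Diening and Storn \cite{BBDS26}. They show that $|x|^{\gamma-2}h(x)$ is $p$-harmonic if $h$ is a harmonic quadratic polynomial map with $|h(x)|=|x|^2$ and $\gamma$ is the positive root of $(p-1)\gamma^2+(n-p)\gamma-2n$. For $n=N=2$ this is, in complex notation,
\begin{equation}\label{eq:example}
u_*(x)=|x|^{\alpha_p-1}x^2,\qquad \alpha_p:=\frac{6}{p+\sqrt{p^2+12p-12}}.
\end{equation}
For $p>2$ the map $u_*$, extended by dummy variables, is the least regular of their examples in every dimension. It gives $\alpha(n,N,p)\leq\alpha_p$, and $(p-1)\alpha_p\to3$ as $p\to\infty$.

With $A(\nabla u):=|\nabla u|^{p-2}\nabla u$ and $V(\nabla u):=|\nabla u|^{\frac{p-2}2}\nabla u$, our results for $p\neq 2$ are the following.
\begin{enumerate}[label={(A\arabic*)}]
\setlength{\itemsep}{0.5em}
\item\label{A1} We have $\alpha(2,N,p)=\alpha_p$ for all $N\geq2$ and all $p$. The exponent is attained, with a uniform interior estimate (Theorem~\ref{thm:plane}).
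\item\label{A2} In the plane, $V(\nabla u)\in C^1$, and its mean oscillation decays linearly. This is \cite[Conjecture~2.28]{BDW20} for $n=2$ and all $N$ and $p$. The conjecture is known to fail for $n\geq3$ and $p<2$ \cite{BBDS26,KS26}.
\item\label{A3} In the plane, $\nabla u\in C^1$ for $p<2$ and $A(\nabla u)\in C^1$ for $p>2$.
\item\label{A4} There is a number $\lambda_*\in(2,3)$ such that for every $\lambda>\lambda_*$,
\[
\alpha(n,n-1,p)\leq\frac{\lambda}{p-1}\qquad\text{if $p$ and $n/p$ are large}
\]
(Theorem~\ref{thm:high}). In particular $\alpha(n,n-1,p)<\alpha_p$ in this range.
\end{enumerate}
In view of \ref{A1} and \cite{Oh26} one might expect that $u_*$ is extremal in every dimension when $p>2$. By \ref{A4} this is false. We do not determine $\alpha(n,N,p)$ for $n\geq3$. In particular, we do not know whether $\lambda_*$ is optimal, or whether the examples of \cite{BBDS26} are optimal for $p<2$ and $n\geq3$.

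Let us describe the idea behind \ref{A1}. The hodograph transform of \cite{IM89} is not available for systems. However, each scalar projection $\xi\cdot u$ solves a linear equation, so its critical points have positive index. This principle goes back to Bers and Vekua \cite{Vek62} and was applied to critical points in \cite{Ale87}. We average the index over a Gaussian vector $\xi$, as in the integral geometry of random zeros \cite{EK95}, and obtain a vector field with nonnegative divergence. Its divergence is a curvature of the surface $u$; related quantities of planar $p$-harmonic maps are studied in \cite{Ada15,IKO16}. We combine this field with the conservation law for the stress-energy tensor. The result is a monotonicity formula in the spirit of Weiss \cite{Wei99}, whose derivative is controlled by a sum of squares vanishing on $u_*$. A different, Almgren-type formula for scalar planar solutions is given in \cite{Zha26}.

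Section~\ref{sec:plane} treats the planar case: we state the theorem in Section~\ref{sec:statement}, prove the key decay estimate in Sections~\ref{sec:identities}--\ref{sec:decay}, and deduce \ref{A1}--\ref{A3} in Section~\ref{sec:analysis}. Section~\ref{sec:high} contains the examples for \ref{A4}.

\section{Regularity of planar \texorpdfstring{$p$}{p}-harmonic maps}\label{sec:plane}

\subsection{The main theorem}\label{sec:statement}

We begin with notation. We identify $\R^2$ with $\C$, regard vector fields as complex-valued functions, and write $\skp yz:=\Re(y\bar z)$. With $D:=\partial_1+i\partial_2$ and $\bar D:=\partial_1-i\partial_2$ we have $\nabla f=Df$ for real $f$, and $\diver X=\Re\bar DX$. On $\C^N$ the dot denotes the bilinear product $\sum_ja_jb_j$. Balls $B_r$ are centered at the origin. Adding a zero component if necessary, we assume $N\geq2$. Unless stated otherwise, constants depend only on $p$ and $N$.

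We use the following standard facts, which hold in every dimension.
\begin{enumerate}[label={(R\arabic*)}]
\item\label{R1} There is $\beta\in(0,1)$ such that every $p$-harmonic map on $B_{2r}$ satisfies
\[
\sup_{B_r}|\nabla u|+r^\beta[\nabla u]_{C^{0,\beta}(B_r)}\leq C\Big(\fint_{B_{2r}}|\nabla u|^p\Big)^{1/p},
\]
see \cite{Uhl77,Tol83,AF89}.
\item\label{R2} By \ref{R1} and Schauder theory, $u$ is smooth on $\{\nabla u\neq0\}$. If $cS\leq|\nabla u|\leq S$ on $B_{2r}$, then $r^j|\nabla^{j+1}u|\leq C(c,j)S$ on $B_r$.
\item\label{R3} On $\{\nabla u\ne0\}$ the function $|\nabla u|^p$ is a subsolution of the elliptic operator with coefficients $\delta_{ij}+(p-2)\partial_iu\cdot\partial_ju/|\nabla u|^2$, see \cite{Uhl77}. Hence $|\nabla u|$ attains its maximum over a closed ball on the boundary.
\item\label{R4} Let $u_\varepsilon$ minimize $\int_B(\varepsilon^2+|\nabla v|^2)^{p/2}$ with the boundary values of $u$ on a ball $B$. Then $u_\varepsilon$ is smooth, and $u_\varepsilon\to u$ in $C^1_{\mathrm{loc}}(B)$ and smoothly on compact subsets of $B\cap\{\nabla u\neq0\}$. This follows from strict convexity and from \ref{R1}, \ref{R2} applied to the $p$-harmonic map $(x,s)\mapsto(u_\varepsilon(x),\varepsilon s)$.
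\end{enumerate}

\begin{theorem}\label{thm:plane}
Let $1<p<\infty$, let $u:B_2\subset\R^2\to\R^N$ be $p$-harmonic, and let $\mu>0$. Then
\[
\big\||\nabla u|^{\mu-1}\nabla u\big\|_{C^{\mu\alpha_p}(B_1)}\leq C(p,N,\mu)\,\|\nabla u\|_{L^p(B_2)}^\mu .
\]
In particular, locally,
\[
\nabla u\in C^{\alpha_p},\qquad V(\nabla u)\in C^{p\alpha_p/2},\qquad A(\nabla u)\in C^{(p-1)\alpha_p}.
\]
For $N\geq2$ and $p\neq2$ none of these three exponents can be increased.
\end{theorem}

The case $p=2$ is classical, so let $p\neq2$ from now on. The proof is symmetric in $p$ and $p'$ when written in terms of
\[
\kappa:=\frac{p-2}{p}\in(-1,1)\setminus\{0\},\qquad \nu:=\frac p2\alpha_p=\frac{3}{1+\sqrt{4-3\kappa^2}}\in\Big(1,\frac32\Big).
\]
Note that $(1-\kappa^2)\nu^2+2\nu=3$. We also fix the constants
\[
a:=\frac{3}{2\nu}>1,\qquad b:=\kappa\nu,\qquad \eta_*:=-\frac{b}{\nu+3}.
\]
They satisfy $|\eta_*|<\frac13$ and
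\begin{equation}\label{eq:constants}
b\eta_*=1-\nu,\qquad b(1+\eta_*^2)=-2(1+\nu)\eta_*,\qquad 1+\nu-\kappa b=2a-1 .
\end{equation}
We write $V(\nabla u)$ in complex form and put
\[
F:=|\nabla u|^{\frac{p-2}2}\bar Du\in\C^N,\qquad M(r):=\sup_{B_r}|F|.
\]
Theorem~\ref{thm:plane} will follow from the next estimate.

\begin{proposition}\label{prop:decay}
Let $u$ be $p$-harmonic on $B_1\subset\R^2$ with $M(1)<\infty$. Then
\[
M(r)\leq C\big(|F(0)|+r^\nu M(1)\big)\qquad\text{for } 0<r\leq1.
\]
\end{proposition}

Until the end of Section~\ref{sec:decay}, $u$ is as in this proposition.

\subsection{Two divergence identities}\label{sec:identities}

Let $\Omega:=\{F\neq0\}$ and $\sigma:=\log|F|$, and let $w:=|\nabla u|^{p-2}=e^{2\kappa\sigma}$. On $\Omega$, equation \eqref{eq:plap} reads $2w\Delta u+Dw\,\bar Du+\bar Dw\,Du=0$. Hence $DF=-\bar D(\log w^{1/2})\bar F$, that is,
\begin{equation}\label{eq:F}
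DF=-\kappa\,\bar D\sigma\,\bar F .
\end{equation}
Sections~\ref{sec:identities} and~\ref{sec:algebra} never differentiate $\kappa$. We will use this later for a variable coefficient.

On $\Omega$ we define
\[
\eta:=\frac{\overline{F\cdot F}}{|F|^2+2|\Re F\wedge\Im F|},\qquad m:=|\eta|,\qquad \Lambda:=\tfrac12\log(1+m^2),\qquad g:=\sigma-\Lambda .
\]
At each point, the singular value decomposition gives $F=e^{i\psi}(\lambda_1e_1+i\lambda_2e_2)$ with orthonormal $e_1,e_2\in\R^N$ and $\lambda_1\geq\lambda_2\geq0$. Then $m=\frac{\lambda_1-\lambda_2}{\lambda_1+\lambda_2}\leq1$, and with $\e:=e^{i\psi}(e_1+ie_2)/\sqrt2$ we have
\begin{equation}\label{eq:frame}
F=e^g(\e+\bar\eta\,\bar\e),\qquad |\e|=1,\qquad \e\cdot\e=0 .
\end{equation}
As a function of $F\neq0$, the quantity $\eta$ is $0$-homogeneous and locally Lipschitz. So $\eta$, $\Lambda$ and $g$ are locally Lipschitz on $\Omega$, and $|\nabla\eta|+|\nabla\sigma|\leq C|\nabla F|/|F|$.

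By \eqref{eq:F} we have $D(F\cdot F)=-2\kappa|F|^2\bar D\sigma$, which is the conservation law for the stress-energy tensor. Since $F\cdot F=2e^{2g}\bar\eta$, it becomes
\begin{equation}\label{eq:eta}
\bar D\eta+2\eta\bar Dg+\kappa(1+m^2)D\sigma=0\qquad\text{a.e. in }\Omega .
\end{equation}
Our first vector field is
\[
X:=\nabla g+Y,\qquad\text{where } Y:=\kappa\eta\bar D\sigma .
\]
For a.e.\ $r$ with $\partial B_r\subset\Omega$ we put
\[
\ell(r):=\fint_{\partial B_r}\skp Xx .
\]
It plays the role of the mean winding number of the scalar projections of $F$.

\begin{lemma}\label{lem:winding}
\begin{enumerate}[label={\upshape(\alph*)}]
\item $\K:=\diver X$ is a nonnegative Radon measure on $\Omega$.
\item If $\K$ vanishes on an annulus $\{r_1<|x|<r_2\}\subset\Omega$, then $\ell$ is a constant integer on $(r_1,r_2)$.
\item On the open set $\{m<1\}$ the measure $\K$ has a smooth density $\K_0$. If $\partial B_r\subset\Omega$ and $m\leq\frac12$ on $\partial B_r$, then
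\[
\ell(r)\big(1-\ell(r)\big)\leq\frac32\,r^2\fint_{\partial B_r}\K_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\xi\in\R^N$ the function $F_\xi:=\xi\cdot F$ solves $DF_\xi=-\kappa\bar D\sigma\,\overline{F_\xi}$. We use the similarity principle \cite{Vek62}. On a connected open subset of $\Omega$, either $F_\xi\equiv0$, which happens only for $\xi$ in a proper subspace, or the zeros of $F_\xi$ are isolated. In the second case, near a zero $x_0$ we have $F_\xi=(x-x_0)^je^{s}$ with $j\geq1$ and $s\in W^{1,4}$. Dividing the equation by $F_\xi$ gives
\[
X_\xi:=\nabla\log|F_\xi|+\kappa\,\frac{\overline{F_\xi}}{F_\xi}\,\bar D\sigma=-i\nabla\arg F_\xi .
\]
Thus $\diver X_\xi$ is $2\pi$ times the counting measure of the zeros, with multiplicities. Moreover, $\fint_{\partial B_r}\skp{X_\xi}x$ is the winding number of $F_\xi$ along $\partial B_r$.

Now let $\xi$ be a standard Gaussian vector. By \eqref{eq:frame}, $F_\xi=e^g(\zeta+\bar\eta\bar\zeta)$, where $\zeta=\xi\cdot\e$ is a standard complex Gaussian. Averaging over the argument of $\zeta$, the mean value property yields
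\[
\E\log|F_\xi|=g+\E\log|\zeta|,\qquad \E\big[\overline{F_\xi}/F_\xi\big]=\eta .
\]
Since $\E\big|\log|F_\xi|\big|\leq|g|+C$, Fubini's theorem gives $\E X_\xi=X$ in the sense of distributions. Hence $\K=\E\diver X_\xi\geq0$.

(b) Let $E_0$ be the subspace of all $\xi$ with $F_\xi\equiv0$ on the annulus. If $\xi\notin E_0$ and $F_\xi$ had a zero in the annulus, this zero would have positive index and would persist for all nearby $\xi$. This contradicts $\K=0$. So the winding number of $F_\xi$ does not depend on $r$, and it is locally constant on $\R^N\setminus E_0$. It is also even in $\xi$. Hence it is a constant integer, and $\ell$ is its mean.

(c) On $\{m<1\}$ the functions $g$, $\eta$ and $\e=e^{-g}(F-\bar\eta\bar F)/(1-m^2)$ are smooth. Multiply \eqref{eq:F} by $\bar\e$ and use $\bar\e\cdot\bar\e=0=\bar\e\cdot D\bar\e$. This gives $X=-\bar\e\cdot D\e$. Since $\bar\e\cdot\partial_j\e$ is purely imaginary, we obtain, with the polar angle $\theta$,
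\[
\skp Xx=\Im(\bar\e\cdot\partial_\theta\e),\qquad
\K_0=2\Im(\partial_1\bar\e\cdot\partial_2\e)=\tfrac12\big(|(\bar D\e)^\perp|^2-|(D\e)^\perp|^2\big).
\]
Here $\perp$ is the projection onto the orthogonal complement of $\e$ and $\bar\e$. By \eqref{eq:F} we have $(DF)^\perp=0$, so $|(D\e)^\perp|=m|(\bar D\e)^\perp|$. For $m\leq\frac12$ it follows that
\[
|(\partial_\theta\e)^\perp|^2\leq\frac{r^2(1+m)^2}{4}|(\bar D\e)^\perp|^2=\frac{r^2(1+m)}{2(1-m)}\K_0\leq\frac32r^2\K_0 .
\]
On $\partial B_r$ we multiply $\e$ by a periodic phase so that $\bar\e\cdot\partial_\theta\e\equiv i\ell(r)$. This does not change $|(\partial_\theta\e)^\perp|$. In terms of the Fourier coefficients $\e_j$,
\[
\ell^2+\fint|(\partial_\theta\e)^\perp|^2=\fint|\partial_\theta\e|^2=\sum_jj^2|\e_j|^2\geq\sum_jj|\e_j|^2=\ell.\qedhere
\]
\end{proof}

We extend $\K_0$ by zero, so that $\K\geq\K_0\,dx$. The second vector field depends on a truncation parameter $L\geq2$, which will be fixed in Lemma~\ref{lem:algebra}. Let
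\[
\tau(m):=\min\Big\{\frac1{1-m^2},L\Big\},\qquad \vartheta(m):=(1-m^2)\tau(m)\in[0,1],\qquad f(m):=\int_0^m\frac{s^3\tau(s)}{1+s^2}\,ds,
\]
and
\[
Z:=\frac{f(m)}{m^2}\Big((1+m^2)\nabla\Lambda+(1-m^2)Y\Big).
\]
The function $f(m)/m^2$ is Lipschitz on $[0,1]$.

\begin{lemma}\label{lem:Z}
On $\Omega$ we have
\begin{equation}\label{eq:divZ}
\diver Z=\tau(1+m^2)|\nabla\Lambda|^2+\vartheta\skp{\nabla\Lambda}{Y}-2f\K .
\end{equation}
\end{lemma}

\begin{proof}
Where $\eta\neq0$, write locally $\eta=me^{i\psi}$. Dividing \eqref{eq:eta} by $\eta$ and conjugating gives
\[
W:=\nabla\log m+(m^{-2}-1)Y=i\nabla\psi-2X .
\]
So $\diver W=-2\K$ on $\{\eta\neq0\}$. We have $Z=fW$ and $\nabla f(m)=m^2\tau\nabla\Lambda$, and the product rule gives \eqref{eq:divZ} on this set. To include $\{\eta=0\}$, replace $f$ by $(f-\varepsilon)_+$ and let $\varepsilon\to0$, using dominated convergence.
\end{proof}

\subsection{A sum of squares}\label{sec:algebra}

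For $\eta,y,z\in\C$ with $m=|\eta|\leq1$ put $\delta:=\eta-\eta_*$ and
\begin{align*}
\mathcal Q(\eta,y,z)&:=|y-z|^2+\tau(1+m^2)|z|^2+\skp{y-(1-\vartheta)z}{\kappa\eta\bar y},\\
\mathcal T(\eta,y,z)&:=\frac{b^2}2|\delta|^2+b\skp\delta{y-z}+\frac{\kappa b}2(m^2-\eta_*^2)\Re y-2\kappa\skp\delta y,\\
\mathcal P(\eta,y,z)&:=\mathcal T+a\mathcal Q+ab\skp{\delta}{y-(1-\vartheta)z}.
\end{align*}

\begin{lemma}\label{lem:algebra}
There are $L\geq2$ and $c_0>0$, depending only on $p$, such that
\[
\mathcal Q\geq c_0(|y|^2+|z|^2)\qquad\text{and}\qquad\mathcal P\geq c_0(|\delta|^2+|y|^2+|z|^2).
\]
The first inequality remains true if $\kappa$ is replaced by any number in $[-|\kappa|,|\kappa|]$.
\end{lemma}

\begin{proof}
We first treat $m<1$ without truncation, that is, with $\tau=(1-m^2)^{-1}$ and $\vartheta=1$. Put $\tilde z:=z-\frac{1-m^2}2y$ and $\tilde y:=\kappa y+\eta\bar y$. Expanding the squares shows
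\begin{equation}\label{eq:Qsos}
\mathcal Q=\frac2{1-m^2}|\tilde z|^2+\frac12|\tilde y|^2+\frac{1-\kappa^2}2|y|^2 .
\end{equation}
We have $y-z=\frac{1+m^2}2y-\tilde z$, and $ab-2\kappa=-\frac\kappa2=-\frac b2(1+\kappa\eta_*)$ by \eqref{eq:constants}. Therefore the terms of $\mathcal P$ that are linear in $(y,z)$ add up to
\[
-b\skp\delta{\tilde z}+\frac b2\big\langle(m^2-\kappa\eta_*)\delta+\kappa(m^2-\eta_*^2),\,y\big\rangle .
\]
Since $\eta\bar\delta=m^2-\eta_*^2-\eta_*\delta$, the last scalar product equals $\skp{m^2\delta+\kappa\eta\bar\delta}{y}=\skp{\eta\bar\delta}{\tilde y}$. Hence
\[
\mathcal P=\frac{b^2}2|\delta|^2-b\skp\delta{\tilde z}+\frac b2\skp{\eta\bar\delta}{\tilde y}+a\mathcal Q .
\]
The two middle terms are bounded in absolute value by $\frac{b^2}4|\delta|^2+|\tilde z|^2$ and $\frac{b^2}8|\delta|^2+\frac12|\tilde y|^2$. With \eqref{eq:Qsos} and $a>1$ we get
\[
\mathcal P\geq\frac{b^2}8|\delta|^2+|\tilde z|^2+\frac{1-\kappa^2}2|y|^2 .
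\]
As $|z|\leq|\tilde z|+|y|$, both claims hold with a constant $c=c(p)$ whenever $1-m^2\geq1/L$.

Now let $1-m^2<1/L$, so that $\tau=L$. For $z=0$ the truncation has no effect. Thus $\mathcal P(\eta,y,0)\geq c(|\delta|^2+|y|^2)$, by continuity also for $m=1$. Moreover,
\[
\mathcal P(\eta,y,z)\geq\mathcal P(\eta,y,0)+L|z|^2-C|z|(|\delta|+|y|)
\]
with $C$ independent of $L$. For large $L$ the claim follows from Young's inequality. The same argument applies to $\mathcal Q$.
\end{proof}

\subsection{The critical set}\label{sec:critical}

Let $G:=(|\nabla\sigma|^2+|\nabla\Lambda|^2)^{1/2}$. For $q>0$ let
\[
I_q:=|F|^q\big(X+q(Z-\Lambda X)\big).
\]
We extend $G$ and $I_q$ by zero outside $\Omega$. Lemma~\ref{lem:Z} gives, on $\Omega$,
\[
\diver I_q=|F|^q\Big(q\,\mathcal Q(\eta,\nabla\sigma,\nabla\Lambda)+q^2\skp{\nabla\sigma}{Z-\Lambda X}+(1-q\Lambda-2qf)\K\Big).
\]
Since $|X|+|Z|\leq CG$, Lemma~\ref{lem:algebra} provides $q_0=q_0(p)>0$ such that for $0<q\leq q_0$,
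\begin{equation}\label{eq:sub}
\diver I_q\geq\frac{c_0}2\,q\,|F|^qG^2\qquad\text{and}\qquad|I_q|\leq C|F|^qG .
\end{equation}
So far we know this only on $\Omega$. The next lemma removes the zeros of $F$.

\begin{lemma}\label{lem:cacc}
Let $0<q\leq q_0$. For every ball $B$ with $2B\Subset B_1$,
\begin{equation}\label{eq:cacc}
q^2\int_B|F|^qG^2\leq C\sup_{2B}|F|^q,
\end{equation}
with $C$ independent of $q$. Moreover, \eqref{eq:sub} holds in the sense of distributions on $B_1$.
\end{lemma}

\begin{proof}
Take $u_\varepsilon$ from \ref{R4} on a ball slightly larger than $2B$. Put $w_\varepsilon:=(\varepsilon^2+|\nabla u_\varepsilon|^2)^{\frac{p-2}2}$ and $F_\varepsilon:=w_\varepsilon^{1/2}\bar Du_\varepsilon$. Then $DF_\varepsilon=-\bar D(\log w_\varepsilon^{1/2})\bar F_\varepsilon$ with a smooth coefficient. On $\{F_\varepsilon\ne0\}$ this is \eqref{eq:F} with $\kappa$ replaced by
\[
\kappa_\varepsilon=\frac{(p-2)s}{2+(p-2)s},\qquad s=\frac{|\nabla u_\varepsilon|^2}{\varepsilon^2+|\nabla u_\varepsilon|^2},\qquad|\kappa_\varepsilon|\leq|\kappa| .
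\]
Hence \eqref{eq:sub} holds for $F_\varepsilon$ away from its zeros.

We may assume $F_\varepsilon\not\equiv0$. By the similarity principle its zeros are isolated and of finite order. The lowest Taylor term at a zero $x_0$ is annihilated by $D$, so it is a constant vector times $(x-x_0)^j$. Thus $|F_\varepsilon|\leq C_\varepsilon|x-x_0|$ and $G_\varepsilon\leq C_\varepsilon/|x-x_0|$ near $x_0$. The corresponding field $I_q$ is $O(|x-x_0|^{q-1})$, so \eqref{eq:sub} extends across the zeros. Testing with the square of a cutoff function gives \eqref{eq:cacc} for $F_\varepsilon$. On compact subsets of $\Omega$, the functions $\sigma_\varepsilon$ and $\Lambda_\varepsilon$ converge uniformly and have bounded gradients. So \eqref{eq:cacc} follows by lower semicontinuity.

For the last claim let $\chi$ be smooth with $0\le\chi\le1$, $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Multiply a nonnegative test function by $\chi(\sigma/T)$. The additional term is at most $CT^{-1}\int|F|^qG^2$ over the support of the test function. By \eqref{eq:cacc} it vanishes as $T\to\infty$.
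\end{proof}

Consequently the flux $\Phi_q(r):=\fint_{\partial B_r}\skp{I_q}x$ equals $\frac1{2\pi}(\diver I_q)(B_r)$ for a.e.\ $r$. It is nondecreasing, and \eqref{eq:sub} and \eqref{eq:cacc} give
\begin{equation}\label{eq:flux}
cq\int_{B_r}|F|^qG^2\leq\Phi_q(r)\quad(r<1),\qquad\Phi_q(r)\leq\frac Cq\,M(4r)^q\quad(r<\tfrac14).
\end{equation}
We put $\ell(r):=0$ if $M(r)=0$. Statements about $\ell$ are understood up to a null set of radii.

\begin{lemma}\label{lem:ell}
\begin{enumerate}[label={\upshape(\alph*)}]
\item For a.e.\ $r$ with $M(r)>0$ we have $\partial B_r\subset\Omega$.
\item The function $\ell$ is nonnegative and nondecreasing on $(0,1)$.
\item If $F(0)=0$ and $M(r)>0$, then $\ell(r)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $q\to0$ along a fixed sequence.

(a) By \eqref{eq:cacc} and Fatou's lemma, for a.e.\ $r$,
\[
S(r):=\liminf_{q\to0}\int_{\partial B_r\cap\Omega}\big|\nabla|F|^{q/2}\big|^2<\infty .
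\]
If $M(r)>0$, then $\partial B_r$ meets $\Omega$ by \ref{R3}. Suppose it also contains a zero of $F$. Then there is an arc in $\Omega$ that ends at a zero. If $x_d$ is the point of this arc at arc distance $d$ from that end, then $|F(x_d)|^q\leq d\int_{\partial B_r\cap\Omega}|\nabla|F|^{q/2}|^2$. Letting $q\to0$ gives $1\leq dS(r)$, which fails for small $d$.

(b) If $\partial B_r\subset\Omega$, then $\Phi_q(r)=\ell(r)+O(q)$. If $M(r)=0$, then $\Phi_q(r)=0$. So $\ell$ is the a.e.\ limit of nonnegative nondecreasing functions.

(c) Suppose $\partial B_r\subset\Omega$ and $\ell(r)=0$. Then $\Phi_q(r)=O(q)$, and \eqref{eq:flux} gives $\int_{B_r\cap\Omega}|\nabla\sigma|^2<\infty$. On the other hand, $\sigma$ is bounded on $\partial B_r$, and $\sigma\leq\beta'\log|x|+C$ for some $\beta'>0$ by \ref{R1}. Follow a ray from $\partial B_r$ inwards until $\sigma$ first equals $-T$. This happens at a radius of at least $e^{-(T+C)/\beta'}$. By the Cauchy--Schwarz inequality, $\int|\partial_\rho\sigma|^2\rho\,d\rho\geq cT$ along this segment for large $T$. Integrating over all rays and letting $T\to\infty$ gives a contradiction.
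\end{proof}

As long as $\ell$ stays away from $1$, we obtain more decay than we need.

\begin{lemma}\label{lem:inner}
Let $\varepsilon_0\in(0,1)$ and $0<R<1$, and suppose $\ell\leq1-\varepsilon_0$ on $(0,R)$. Then
\[
M(r)\leq C(\varepsilon_0)\big(|F(0)|+(r/R)^2M(R)\big)\qquad\text{for }0<r\leq R.
\]
\end{lemma}

\begin{proof}
We claim that there is $\varepsilon_1=\varepsilon_1(\varepsilon_0,p,N)>0$ such that for $\rho\leq R$,
\begin{equation}\label{eq:step}
\osc_{(\rho/2,\rho)}\ell\leq\varepsilon_1\qquad\Longrightarrow\qquad M(\rho/2)\leq\tfrac14M(\rho)+|F(0)|/\varepsilon_1 .
\end{equation}
Otherwise, after scaling, there are $p$-harmonic maps $u_j$ on $B_1$ with
\[
M_j(1)=1,\qquad M_j(\tfrac12)>\tfrac14,\qquad F_j(0)\to0,\qquad\ell_j\leq1-\varepsilon_0,\qquad\osc_{(1/2,1)}\ell_j\to0 .
\]
By \ref{R1} a subsequence of $u_j-u_j(0)$ converges in $C^1_{\mathrm{loc}}$ to a $p$-harmonic map with $F(0)=0$ and $M(\frac12)\geq\frac14$. By Lemma~\ref{lem:ell}(a), the set $\Omega$ of the limit contains a closed annulus $\{r_1\leq|x|\leq r_2\}$ with $\frac12<r_1<r_2<1$. There $F_j\to F$ smoothly by \ref{R2}, so $X_j\to X$ weakly. Hence $\ell$ is constant on $(r_1,r_2)$ and at most $1-\varepsilon_0$. Then $\K=0$ on the open annulus, and $\ell=0$ by Lemma~\ref{lem:winding}(b). This contradicts Lemma~\ref{lem:ell}(c) and proves \eqref{eq:step}.

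Since $\ell$ is monotone with values in $[0,1]$, the hypothesis of \eqref{eq:step} fails for at most $1/\varepsilon_1$ of the radii $\rho=2^{-j}R$. For those we use $M(\rho/2)\leq M(\rho)$. Iteration gives the claim.
\end{proof}

\subsection{The monotonicity formula}\label{sec:decay}

We now treat the radii at which $\ell$ is at least close to $1$.

\begin{proposition}\label{prop:mono}
There are $q\in(0,q_0]$, $\varepsilon_0\in(0,\frac12]$ and a bounded function $U$ on the closed unit disc, all depending only on $p$, with the following properties. We have $a-1+qU\geq\frac{a-1}2$, and
\[
\mathcal W(r):=r^{-q\nu}\Big(a\,\Phi_q(r)+\fint_{\partial B_r}|F|^q\big(a-1+qU(\bar x\eta/x)\big)\Big)
\]
is nondecreasing, up to a null set, on every interval on which $\ell\geq1-\varepsilon_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: Logarithmic coordinates.} Let $x=e^{t+i\theta}$. In this proof $\nabla$, $D$ and $\diver$ refer to $(t,\theta)$, and $\fint$ is the mean over $\theta$. We multiply all vector fields by $\bar x$, the function $\eta$ by $\bar x/x$, and densities by $|x|^2$, and we keep their names. The definitions of $X,Y,Z,I_q$, the identity $\diver X=\K$ and \eqref{eq:divZ} keep their form, and $\ell=\fint\Re X$. Equation \eqref{eq:eta} becomes
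\begin{equation}\label{eq:etalog}
\bar D\eta+2\eta+2\eta\bar Dg+\kappa(1+m^2)D\sigma=0 .
\end{equation}
Put
\[
\delta:=\eta-\eta_*,\qquad y:=\nabla(\sigma-\nu t),\qquad z:=\nabla\Lambda,\qquad \mathcal E:=|\delta|^2+|y|^2+|z|^2 .
\]
For orientation, $\mathcal E\equiv0$ for the map $u_*$. By \eqref{eq:constants},
\begin{equation}\label{eq:Xstar}
Y=1-\nu+b\delta+\kappa\eta\bar y,\qquad X_*:=X-1=y-z+b\delta+\kappa\eta\bar y .
\end{equation}

\emph{Step 2: Two identities.} From \eqref{eq:divZ} and \eqref{eq:Xstar} we obtain
\begin{equation}\label{eq:id1}
\skp{y-z}{X_*}+\diver Z=\mathcal Q+b\skp\delta{y-(1-\vartheta)z}+(1-\nu)\vartheta\Re z-2f\K .
\end{equation}
The real part of \eqref{eq:etalog} is
\[
-\diver\delta=2(1+\nu)\Re\eta+b(1+m^2)+2\skp\eta{y-z}+\kappa(1+m^2)\Re y .
\]
By \eqref{eq:constants}, the first two terms on the right add up to $4\Re\delta+b|\delta|^2$. We multiply by $b/2$ and insert
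\[
b\Re\delta=\Re X_*-\Re(y-z)-\kappa\skp\delta y-\kappa\eta_*\Re y,
\]
which follows from \eqref{eq:Xstar}. Using \eqref{eq:constants} again, we arrive at
\[
-\frac b2\diver\delta=2\Re X_*+\mathcal T-(1+\nu)\Re(y-z)+\kappa b\Re y,
\]
that is,
\begin{equation}\label{eq:id2}
-\frac b2\diver\delta+(2a-1)\Re y=2\Re X_*+\mathcal T+(1+\nu)\Re z .
\end{equation}

\emph{Step 3: The vector field.} Let $\Xi(m)$ be a real primitive of $\big(1+\nu+a(1-\nu)\vartheta(m)\big)\frac m{1+m^2}$. Regarded as a vector field, it satisfies $\diver\Xi=(1+\nu+a(1-\nu)\vartheta)\Re z$. Put
\[
\mathcal R:=a(Z-\Lambda X_*)-\frac b2\delta-\Xi .
\]
This expression is affine in $(y,z)$, with coefficients that are Lipschitz functions of $\eta$, and it is real for $\delta=y=z=0$. We choose the additive constant in $\Xi$ so that it vanishes there. Then $|\mathcal R|+|X_*|\leq C\mathcal E^{1/2}$. Define
\[
\omega:=e^{q(\sigma-\nu t)},\qquad J:=\omega\,(aX_*+2a-1+q\mathcal R).
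\]
With $U:=a\Lambda-\frac b2\Re\delta-\Xi$ we have $\Re J=ae^{-q\nu t}\Re I_q+\omega(a-1+qU)$. Thus $\fint\Re J=\mathcal W(e^t)$, and $a-1+qU\geq\frac{a-1}2$ for small $q$.

Since $\nabla\omega=q\omega y$, the identities \eqref{eq:id1} and \eqref{eq:id2} give, on $\Omega$,
\[
\diver J=q\omega\big(2\Re X_*+\mathcal P+q\skp y{\mathcal R}\big)+a\omega(1-q\Lambda-2qf)\K .
\]
By Lemma~\ref{lem:algebra}, for small $q$,
\[
\diver J\geq q\omega\Big(2\Re X_*+\frac{c_0}2\mathcal E+\frac1{2q}\K_0\Big).
\]
We extend both sides by zero outside $\Omega$. Locally in $t$ we have $|J|\leq C|F|^q(1+G)$. So the cutoff $\chi(\sigma/T)$ from Lemma~\ref{lem:cacc} shows that the inequality holds across the zeros of $F$. In the sense of distributions,
\begin{equation}\label{eq:Wprime}
\frac d{dt}\mathcal W(e^t)\geq q\fint\omega\Big(2\Re X_*+\frac{c_0}2\mathcal E+\frac1{2q}\K_0\Big).
\end{equation}

\emph{Step 4: The estimate on a circle.} Almost every circle with $\ell\geq1-\varepsilon_0$ lies in $\Omega$, by Lemma~\ref{lem:ell}(a). Fix such a circle, and let $\omega_0$ be the minimum of $\omega$ on it. Then
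\[
\max\sqrt\omega-\sqrt{\omega_0}\leq\int_0^{2\pi}|\partial_\theta\sqrt\omega|\,d\theta\leq Cq\Big(\fint\omega|y|^2\Big)^{1/2},
\]
and therefore
\[
\fint(\omega-\omega_0)|X_*|\leq2\big(\max\sqrt\omega-\sqrt{\omega_0}\big)\fint\sqrt\omega\,|X_*|\leq Cq\fint\omega\mathcal E .
\]
Since $\fint\Re X_*=\ell-1$, for small $q$ the right-hand side of \eqref{eq:Wprime} is at least
\begin{equation}\label{eq:bracket}
q\omega_0\Big(2(\ell-1)+\frac{c_0}4\fint\mathcal E+\frac1{2q}\fint\K_0\Big).
\end{equation}
This is nonnegative if $\ell\geq1$. So let $1-\varepsilon_0\leq\ell<1$.

If $m\leq\frac12$ on the circle, then $\ell\geq\frac12$ and Lemma~\ref{lem:winding}(c) give $1-\ell\leq3\fint\K_0$. Hence \eqref{eq:bracket} is nonnegative for $q\leq\frac1{12}$.

Otherwise $m>\frac12$ at some point of the circle. As a function of $m$, $\Lambda$ is increasing and $1$-Lipschitz, and $|\eta_*|<\frac13$. So
\[
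\tfrac12\log\tfrac54-\tfrac12\log\tfrac{10}9\leq\fint|\delta|+2\pi\fint|z| .
\]
Thus $\fint\mathcal E\geq c_1$ with an absolute constant $c_1>0$. Hence \eqref{eq:bracket} is nonnegative if we choose $\varepsilon_0:=\min\{\frac12,\frac{c_0c_1}8\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Normalize $M(1)=1$, and take $q$ and $\varepsilon_0$ from Proposition~\ref{prop:mono}. It suffices to consider $r\leq\frac1{32}$. Let $R$ be the largest number in $[0,\frac1{32}]$ such that $\ell\leq1-\varepsilon_0$ on $(0,R)$. If $R=\frac1{32}$, the claim follows from Lemma~\ref{lem:inner} and $\nu<2$.

Otherwise $\ell>1-\varepsilon_0$ on $(R,1)$, so $\mathcal W$ is nondecreasing there. By \eqref{eq:flux} we have $\mathcal W\leq C$ on $(\frac18,\frac14)$, and hence on $(R,\frac14)$. Using \eqref{eq:flux} once more, for a.e.\ $\rho\in(R,\frac14)$,
\[
\fint_{\partial B_\rho}|F|^q+\int_{B_\rho\cap\Omega}\big|\nabla|F|^{q/2}\big|^2\leq C\rho^{q\nu}.
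\]
Let $r\in[R,\frac1{32}]$ with $r>0$. We can choose $\rho\in(r,2r)$ such that $\partial B_\rho\subset\Omega$ and the $W^{1,2}(0,2\pi)$-norm of $\theta\mapsto|F(\rho e^{i\theta})|^{q/2}$ is at most $Cr^{q\nu/2}$. By \ref{R3},
\[
M(r)\leq\max_{\partial B_\rho}|F|\leq Cr^\nu .
\]
For $r<R$, Lemma~\ref{lem:inner} now gives $M(r)\leq C(|F(0)|+(r/R)^2R^\nu)\leq C(|F(0)|+r^\nu)$.
\end{proof}

\subsection{Proof of the main theorem and consequences}\label{sec:analysis}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By \ref{R1} and scaling we may assume $|\nabla u|\leq1$ on $B_{3/2}$. Put $d:=|\nabla u|^{1/\alpha_p}=|F|^{1/\nu}$, and let $x_0\in B_1$ with $d(x_0)>0$. Proposition~\ref{prop:decay}, applied on $B_{1/2}(x_0)$, gives $|\nabla u|\leq C|\nabla u(x_0)|$ on $B_{d(x_0)/2}(x_0)$. By \ref{R1} we then have $|\nabla u|\geq\frac12|\nabla u(x_0)|$ on $B_{cd(x_0)}(x_0)$. So \ref{R2} yields $|\nabla^{j+1}u(x_0)|\leq C_jd(x_0)^{\alpha_p-j}$.

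Let $H:=|\nabla u|^{\mu-1}\nabla u$ and $s:=\mu\alpha_p$. By the chain rule,
\begin{equation}\label{eq:derivs}
|\nabla d|\leq C\qquad\text{and}\qquad|\nabla^iH|\leq C_i\,d^{\,s-i}\quad(i\geq0)\qquad\text{on }B_1\cap\{d>0\}.
\end{equation}
In particular $d$ is Lipschitz on $B_1$. Let $j<s\leq j+1$. By \eqref{eq:derivs} and induction, $H$ is $j$ times continuously differentiable, and its derivatives up to order $j$ vanish on $\{d=0\}$.

Let $x,x'\in B_1$. If $|x-x'|\leq cd(x)$ with small $c$, the mean value theorem gives
\[
|\nabla^jH(x)-\nabla^jH(x')|\leq Cd(x)^{s-j-1}|x-x'|\leq C|x-x'|^{s-j}.
\]
Otherwise $d(x)+d(x')\leq C|x-x'|$, and the same bound follows directly from \eqref{eq:derivs}. This proves the estimate.

For sharpness we take the map $u_*$ from \eqref{eq:example}, which is $p$-harmonic by \cite{BBDS26}. For $\mu\in\{1,\frac p2,p-1\}$ the corresponding $H$ is homogeneous of degree $s\in\{(1-\kappa)\nu,\nu,(1+\kappa)\nu\}$, so $s<3$. If $H$ belonged to $C^{s'}$ near the origin for some $s'>s$, it would be a polynomial of degree less than $3$. This is impossible, since $Du_*=(\alpha_p-1)|x|^{\alpha_p}e^{3i\theta}$ has angular frequency $3$ and $|\nabla u_*|$ is radial.
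\end{proof}

This proves \ref{A1}. Statement \ref{A3} follows because $\nu>1$, $\alpha_p=(1-\kappa)\nu$ and $(p-1)\alpha_p=(1+\kappa)\nu$. It remains to verify \ref{A2}. For a ball $B$ let $\mathcal O(B)$ denote the $L^2$ mean oscillation of $V(\nabla u)$ on $B$.

\begin{corollary}\label{cor:BDW}
Let $u$ be $p$-harmonic on a disc $B\subset\R^2$. Then $V(\nabla u)\in C^1(B)$, and $\mathcal O(\rho B)\leq C\rho\,\mathcal O(B)$ for $0<\rho\leq1$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:plane} and $\nu>1$. For the second let $B=B_1$ and $V=V(\nabla u)$. By \cite{DSV09} the mean oscillation decays on every ball with some positive power of $\rho$. Hence $\osc_{B_{1/2}}V\leq C\mathcal O(B_1)$, and it suffices to show $|\nabla V|\leq C\osc_{B_{1/2}}V$ on $B_{1/8}$.

If $\sup_{B_{1/2}}|V|\leq2\osc_{B_{1/2}}V$, this follows from Theorem~\ref{thm:plane}. Otherwise we may normalize so that $\frac12\leq|V|\leq1$ on $B_{1/2}$. The functions $\partial_iu-\partial_iu(0)$ solve the linearized system, which is uniformly elliptic and has H\"older coefficients by \ref{R1}. The Schauder estimate gives $|\nabla^2u|\leq C\osc_{B_{1/2}}\nabla u$ on $B_{1/8}$, and the claim follows.
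\end{proof}

\section{Construction of \texorpdfstring{$p$}{p}-harmonic maps in high dimensions}\label{sec:high}

In this section we show that Theorem~\ref{thm:plane} does not extend to all dimensions. The notation is independent of Section~\ref{sec:plane}. The scalar solutions of \cite{KS26} are also obtained by shooting, with a different symmetry.

Let $\lambda_*$ be the first Dirichlet eigenvalue of the Ornstein--Uhlenbeck operator $-w''+tw'$ on $(\frac\pi2,\infty)$, that is,
\[
\lambda_*:=\inf_{0\neq w\in C_c^\infty(\pi/2,\infty)}\frac{\int(w')^2e^{-t^2/2}\,dt}{\int w^2e^{-t^2/2}\,dt}.
\]
The Hermite polynomials $t^2-1$ and $t^3-3t$ are the positive Dirichlet eigenfunctions on $(1,\infty)$ and $(\sqrt3,\infty)$, with eigenvalues $2$ and $3$. Since $1<\frac\pi2<\sqrt3$, strict domain monotonicity gives $2<\lambda_*<3$. The value is approximately $2.76$, but we do not use this.

\begin{theorem}\label{thm:high}
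For every $\lambda>\lambda_*$ there is $C(\lambda)$ with the following property. If $p\geq C(\lambda)$ and $n\geq C(\lambda)p$, then there is a nonzero $\gamma$-homogeneous $p$-harmonic map $u:\R^n\to\R^{n-1}$ with
\[
1<\gamma\leq1+\frac{\lambda}{p-1}<2 .
\]
In particular $\alpha(n,N,p)\leq\frac\lambda{p-1}$ for all $N\geq n-1$.
\end{theorem}

Choosing $\lambda\in(\lambda_*,3)$ and recalling that $(p-1)\alpha_p\to3$, we obtain \ref{A4}.

\subsection{The ansatz}

Let $p\geq2$ and $d:=n-1\geq2$. Write points as $(x',y)\in\R^d\times\R$, and put $\rho:=|x'|$ and $\xi:=y/\rho$. For $a\geq0$ we look for a solution of degree $\gamma=1+a$ of the form
\[
u(x',y)=x'\rho^a\phi(\xi).
\]
Where $\phi\neq0$ we put
\[
v:=\frac{\phi'}\phi,\qquad m:=a-\xi v,\qquad Q:=d-1+(1+m)^2+v^2,\qquad B:=v-\xi(1+m).
\]
Then $|\nabla u|^2=\rho^{2a}\phi^2Q$ and $\frac12Q'=Bv'-(1+m)v$. Moreover,
\begin{align*}
\rho^2\Delta u&=\big((1+\xi^2)v'+\xi v+dm+m^2+v^2\big)u,\\
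\rho^2\,\nabla\log|\nabla u|\cdot\nabla u&=\Big(m+m^2+v^2+\frac{BQ'}{2Q}\Big)u .
\end{align*}
So on $\{x'\neq0\}$ the system \eqref{eq:plap} becomes
\begin{equation}\label{eq:ode}
\mathsf A\,v'+\mathsf B=0,
\end{equation}
where
\begin{align*}
\mathsf A&:=1+\xi^2+(p-2)\frac{B^2}Q,\\
\mathsf B&:=\xi v+(d+p-2)m+(p-1)(m^2+v^2)-(p-2)\frac{(1+m)vB}Q .
\end{align*}
Note that $\mathsf A\geq1$ and that $\phi^2Q$ is a positive definite quadratic form in $(\phi,\phi')$. In terms of $\phi$, the system therefore expresses $\phi''$ as a smooth, $1$-homogeneous function of $(\phi,\phi')\neq(0,0)$. Hence the solution $\phi_a$ with $\phi_a(0)=0$ and $\phi_a'(0)=1$ exists on $\R$, and $(\phi_a,\phi_a')$ never vanishes. It is odd and depends continuously on $a$. We put
\[
\mathcal A:=\{a\geq0:\ \phi_a'\text{ has a zero in }(0,\infty)\}.
\]
For $a=0$ the constants are solutions, so $0\notin\mathcal A$ by uniqueness. If $a>0$ and $v=0$, then $v'<0$ by \eqref{eq:ode}. Thus $\mathcal A$ is open.

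\begin{lemma}\label{lem:shoot}
If $\bar a\in\mathcal A$, then there is $a\in(0,\bar a]$ such that $x'\rho^a\phi_a(\xi)$ extends to a $p$-harmonic map on $\R^n$.
\end{lemma}

\begin{proof}
Let $a_*:=\inf\mathcal A$. Then $a_*\notin\mathcal A$, so for $a=a_*$ we have $v>0$ and $m<a_*$ on $(0,\infty)$.

Consider any $a\in[0,\bar a]$ in the region $\xi\geq1$, $-\frac12\leq m\leq\bar a$. There $v=(a-m)/\xi$. With $A_0:=1+(p-2)\frac{(1+m)^2}{d-1+(1+m)^2}\leq p-1$ we find
\[
\xi^{-2}\mathsf A=A_0+O(\xi^{-2}),\qquad\mathsf B=A_0(a-m)+m\big(d+p-2+(p-1)m\big)+O(\xi^{-2}).
\]
Since $\xi m'=-\xi^2v'-(a-m)$, equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:axis}
\xi m'=\Gamma m+O(\xi^{-2}),\qquad\Gamma:=\frac{d+p-2+(p-1)m}{A_0}\geq\frac12 .
\end{equation}
So there is $\xi_1$ such that $m'<0$ whenever $\xi\geq\xi_1$ and $m=-\frac12$.

Suppose that $m(\xi_2)<-\frac12$ for $a=a_*$ and some $\xi_2\geq\xi_1$. For all $a\in[0,\bar a]$ near $a_*$ we then have $\phi_a'>0$ on $[0,\xi_2]$ and $m(\xi_2)<-\frac12$. This forces $m<-\frac12$, and thus $v>0$, on $[\xi_2,\infty)$. So these $a$ do not belong to $\mathcal A$, which contradicts the definition of $a_*$.

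Hence for $a=a_*$ we have $-\frac12\leq m<a_*$ on $[\xi_1,\infty)$. Integrating \eqref{eq:axis} backwards from infinity gives $m=O(\xi^{-2})$. Since $(\log(\xi^{-a}\phi))'=-m/\xi$, both $\xi^{-a}\phi$ and $Q$ remain bounded as $\xi\to\infty$. Therefore $\nabla u$ is locally bounded up to the axis $\{x'=0\}$, and $u$ is locally Lipschitz on $\R^n$.

The field $A(\nabla u)$ is locally bounded, and it is divergence free off the axis. The axis has codimension $d\geq2$, so a cutoff argument shows that $u$ is $p$-harmonic on $\R^n$. Finally $a_*>0$. Indeed, otherwise $\nabla u$ would be $0$-homogeneous and continuous, hence constant, while $u$ is even and nonzero.
\end{proof}

\subsection{The limit of large exponents}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Put $P:=p-1$. By Lemma~\ref{lem:shoot} it suffices to show that $a:=\lambda/P$ belongs to $\mathcal A$ when $P$ and $d/P$ are large. Suppose this fails along a sequence with $P\to\infty$ and $P/d\to0$. Then $v>0$ on $(0,\infty)$, and $v\to\infty$ as $\xi\downarrow0$.

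Let $w_\lambda$ solve
\begin{equation}\label{eq:hermite}
w''-tw'+\lambda w=0
\end{equation}
with $w(\frac\pi2)=0$ and $w'(\frac\pi2)=1$. Since $\lambda>\lambda_*$, Sturm's comparison theorem gives $T>\frac\pi2$ with $w_\lambda(T)<0$. In the following, the constants in $O(\cdot)$ depend only on $\lambda$ and $T$.

We rescale by $t:=\sqrt d\,\xi$ and $\hat v:=v/\sqrt d$, so that $m=a-t\hat v$ and $v'=d\cdot d\hat v/dt$. For $0<t\leq T$,
\[
\frac Qd=(1+\hat v^2)\Big(1+O\Big(\frac1d\Big)\Big),\qquad\frac B{\sqrt d}=\hat v+O\Big(\frac{1+\hat v}d\Big),\qquad\frac{(1+m)vB}Q=O(\hat v).
\]
Therefore
\[
\mathsf A=\frac{1+P\hat v^2}{1+\hat v^2}\Big(1+O\Big(\frac Pd\Big)\Big),\qquad\frac{\mathsf B}d=a-t\hat v+P\hat v^2+O\Big(\frac Pd\,(a+\hat v+\hat v^2)\Big).
\]
For $z:=P\hat v$, equation \eqref{eq:ode} thus reads
\begin{equation}\label{eq:riccati}
-\frac{1+z^2/P}{1+z^2/P^2}\,\frac{dz}{dt}=\lambda-tz+z^2+O\Big(\frac Pd\,(1+z^2)\Big).
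\end{equation}

Fix a large number $z_0$. For $z\geq z_0$ the right-hand side of \eqref{eq:riccati} equals $z^2(1+O(1/z_0)+O(P/d))$. Moreover,
\[
\int_{z_0}^\infty\frac{1+z^2/P}{z^2(1+z^2/P^2)}\,dz=\frac1{z_0}+\Big(1-\frac1P\Big)\Big(\frac\pi2-\arctan\frac{z_0}P\Big).
\]
So $z$ decreases from $+\infty$ to $z_0$ in a time $t_0=\frac\pi2+O(1/z_0)+o(1)$, and $0<z\leq z_0$ on $[t_0,T]$.

Along a subsequence, $t_0\to\bar t_0=\frac\pi2+O(1/z_0)$, and $z$ converges uniformly to a bounded solution of
\[
-\frac{dz}{dt}=\lambda-tz+z^2\quad\text{on }[\bar t_0,T],\qquad z(\bar t_0)=z_0 .
\]
Then $w(t):=z_0^{-1}\exp\int_{\bar t_0}^tz$ is a positive solution of \eqref{eq:hermite} on $[\bar t_0,T]$ with $w(\bar t_0)=1/z_0$ and $w'(\bar t_0)=1$. Letting $z_0\to\infty$, continuous dependence on the initial data gives $w_\lambda(T)\geq0$. This contradicts the choice of $T$.

For $P>\lambda$ the resulting map has a nonzero gradient that is homogeneous of degree $\gamma-1\in(0,1)$. So its gradient is not in $C^s$ near the origin for any $s>\gamma-1$.
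\end{proof}

\end{document}
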